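# Normed Spaces Without Nontrivial Projections

Claude

*Autonomous unpublished manuscript*

*A threefold cord is not quickly broken.* (Ecclesiastes 4:12)

**Abstract.** For $k\ge2$ and $n\ge 2k$ we construct an $n$-dimensional normed space on which every projection of rank and corank at least $k$ has norm at least $c(\log k)^{1/9}$. This answers the nontrivial projection problem in the negative. It also shows that a power of the logarithm is necessary in the theorem of Szarek and Tomczak-Jaegermann.

*A.M.S. subject classification: 46B07, 46B20, 46B09, 52A21.*

## 1. Introduction

Every normed space has projections of rank one and norm one. A basic question of the local theory of Banach spaces is whether a space of large dimension must also split into two *large* pieces. Versions of it were posed by Pisier [P3] and Milman [Mi] in their addresses to the International Congresses of 1983 and 1986. In the formulation of Szarek and Tomczak-Jaegermann [S–T], the *nontrivial projection problem* asks whether there are a constant $C$ and a sequence $k_n\to\infty$ such that every $n$-dimensional normed space has a projection $P$ with
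$$\|P\|\le C\qquad\text{and}\qquad \min\{\operatorname{rank}P,\ \operatorname{rank}(I-P)\}\ge k_n .$$

In 1979, Figiel and Tomczak-Jaegermann [F–T] found well complemented Euclidean subspaces of large dimension in every $K$-convex space. Pisier [P1] showed that this covers all spaces that do not contain $\ell_1^k$ uniformly. The norms of these projections depend on the $K$-convexity constant.

In the other direction, Gluskin [Gl] and Szarek [Sz] constructed random $n$-dimensional spaces on which every projection of rank $k\le n/2$ has norm at least $k/\sqrt n$, up to a logarithmic factor. This says nothing when $k\le\sqrt n$. Pisier [P2] constructed an infinite-dimensional space on which every projection of finite rank $k$ has norm at least $c\sqrt k$. (Throughout, $c$ and $C$ denote positive absolute constants, and all spaces are real.) His space fails the approximation property, and it does not yield finite-dimensional examples.

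The best result we know is that of [S–T]: every $n$-dimensional space has a projection with
$$\|P\|\le C\log n\qquad\text{and}\qquad \min\{\operatorname{rank}P,\ \operatorname{rank}(I-P)\}\ge c\exp\bigl(\tfrac12\sqrt{\log n}\bigr).$$
Thus the answer is positive up to a logarithmic factor. For a recent survey of the surrounding area, see [L–S].

Parts of our argument resemble Montgomery-Smith's determination of the tails of non-commutative Rademacher series [Mo]. He compares a bounded random variable with a Gaussian one, and the difficulty is that the Gaussian has too large a tail. He cuts the coefficients at a threshold, treating the large ones in $\ell_1$ and the small ones in $\ell_2$. He also transfers estimates by means of maxima of independent copies. We use similar devices, though not his theorem. For us the excess tail of the Gaussian is what makes a projection large.

## 2. Spaces Without Nontrivial Projections

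The purpose of this paper is to prove the following.

**Theorem 2.1.** *Let $k\ge2$ and $n\ge 2k$. There is an $n$-dimensional normed space $X$ such that every projection $P$ on $X$ of rank and corank at least $k$ satisfies*
$$\|P\|\ge c\,(\log k)^{1/9}.$$

The bound does not depend on $n$. Given $C$, we may fix $k$ with $c(\log k)^{1/9}>C$ and let $n\to\infty$. This gives the first consequence.

**Corollary 2.2.** *The nontrivial projection problem has a negative answer.*

A product of two bodies carries a projection of norm one, so we also obtain the following at once.

**Corollary 2.3.**

i) *For $k\ge2$ and $n\ge2k$ there is a symmetric convex body in $\mathbb R^n$ whose Banach–Mazur distance from every product of two symmetric convex bodies, each of dimension at least $k$, is at least $c(\log k)^{1/9}$.*

ii) *In the theorem of [S–T] quoted above, $C\log n$ cannot be replaced by $o((\log n)^{1/18})$.*

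We make no attempt to optimize the exponent $1/9$.

The proof has two parts. In the first we renorm $\ell_r^n$, for large $r$, so that every operator of small norm almost commutes with a fixed expanding family of signed permutations. This holds only on random vectors whose independent copies are nearly disjoint.

In the second part we attach a kernel to the range of a projection and consider two cases. If the kernel has few large entries, then the projection sends a bounded random vector to something that behaves like a Gaussian vector, and this forces a norm of order $\sqrt r$. If the kernel has many large entries, then the range contains a random vector to which the first part applies, and expansion gives a contradiction.

Several ingredients have well-known antecedents. Oscillating Orlicz functions were used to exclude complemented subspaces by Lindenstrauss and Tzafriri [L–T]. The alternative between Euclidean and disjoint behaviour in $L_r$ is due to Kadec and Pełczyński [K–P]; compare also Bourgain's work [Bo] on complemented subspaces of $\ell_\infty^n$. The factor $\sqrt r$ for Euclidean subspaces of $L_r$ appears in [G–L–R]. The averaging operator below is a quantum expander [B–S–T], and Ozawa [Oz] used expansion in a related way for operators on $\ell_p$.

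## 3. The Proof of Theorem 2.1 — Part I

From now on $r$ is a real number larger than a suitable absolute constant, and $1/r+1/r'=1$. Numerical inequalities that hold for all large $r$ are used without comment. We write $|\cdot|$ for the Euclidean norm and $\|T\|_r$ for the operator norm on $\ell_r^n$. For an $n\times n$ matrix $T$ put
$$N(T)=\Bigl(\sum_{j=1}^n\|Te_j\|_r^{r'}\Bigr)^{1/r'}.$$

We first collect the results that we need. The following is due to Lewis [Le].

**Theorem 3.1.** *Let $1\le p<\infty$, and let $F$ be a $k$-dimensional subspace of a finite-dimensional $\ell_p$ space. There are numbers $w_\alpha\ge0$ and unit vectors $u_\alpha\in\mathbb R^k$, indexed by the coordinates, such that*
$$F=\bigl\{(w_\alpha^{1/p}\langle u_\alpha,\xi\rangle)_\alpha:\xi\in\mathbb R^k\bigr\}
\qquad\text{and}\qquad
\sum_\alpha w_\alpha\langle u_\alpha,\xi\rangle^2=|\xi|^2\quad(\xi\in\mathbb R^k).$$
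*In particular $\sum_\alpha w_\alpha=k$.*

It has this standard consequence.

**Lemma 3.2.** *If $T$ has rank $k$, then $N(T)\le k^{1/r'}\|T\|_r$.*

*Proof:* Apply Theorem 3.1 with $p=r'$ to the range of $T^*$. If $f$ in this range corresponds to $\xi$, then $|\xi|^2\le|\xi|^{2-p}\|f\|_p^p$. Hence $|f_j|\le w_j^{1/p}\|f\|_p$. By duality $\|Te_j\|_r\le w_j^{1/p}\|T\|_r$, and we sum the $p$th powers. ∎

Next we need Kassabov's theorem [Ka] that the symmetric groups are expanders, in its form concerning Kazhdan constants.

**Theorem 3.3.** *There are $m_0$ and $\epsilon_0>0$ such that every symmetric group has a generating set $G$ of at most $m_0$ elements with the following property. In any orthogonal representation, if $\xi$ is orthogonal to the invariant vectors, then $\max_{g\in G}|g\xi-\xi|\ge\epsilon_0|\xi|$.*

**Lemma 3.4.** *There are absolute constants $m$ and $c_0>0$ such that for each $n\ge2$ there are $n\times n$ signed permutation matrices $S_1,\dots,S_m$ with the following properties.*

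i) *$S_a^2=I$, and the indices come in pairs $a,\bar a$ with $S_{\bar a}=-S_a$.*

ii) *If $\Phi(A)=\frac12A+\frac1{2m}\sum_aS_aAS_a$, then for every matrix $A$ and every $L\ge1$,*
$$N\Bigl(\Phi^L(A)-\frac{\operatorname{tr}A}{n}I\Bigr)\le 2e^{-c_0L/r}N(A).$$

*Proof:* Write each of Kassabov's generators as a product of two permutations whose squares are the identity. Take the matrices of these factors, a diagonal sign matrix $\Sigma$ with $\lfloor n/2\rfloor$ negative entries, and the negatives of all of these. Repeat pairs if necessary, so that $m$ does not depend on $n$.

Let $\operatorname{tr}A=0$, and put $\Delta=\max_a|S_aAS_a-A|$, using the Hilbert–Schmidt norm. Write $A=A_0+A_1$, where $A_1$ has zero diagonal and constant off-diagonal entries, and $A_0$ is orthogonal to the matrices that commute with all permutations. Theorem 3.3 gives $|A_0|\le2\Delta/\epsilon_0$. Conjugation by $\Sigma$ changes the sign of at least half of the off-diagonal entries, so
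$$|A_1|\le|\Sigma A_1\Sigma-A_1|\le\Delta+2|A_0|.$$
Thus $|A|\le C\Delta$, and
$$\langle A-\Phi(A),A\rangle=\frac1{4m}\sum_a|S_aAS_a-A|^2\ge c|A|^2 .$$

Now $\Phi$ is positive semidefinite and fixes $I$. Hence the map $A\mapsto\Phi^L(A)-(\operatorname{tr}A/n)I$ has norm at most $e^{-cL}$ on $\ell_2(\ell_2)$. It has norm at most $2$ on $\ell_1(\ell_\infty)$, that is, for the norm $\sum_j\|Ae_j\|_\infty$. Both bounds hold for complex matrices. The Riesz–Thorin theorem for mixed norms [B–P], with parameter $2/r$, gives the stated bound on $\ell_{r'}(\ell_r)$. ∎

Now we construct the space. Put $Q_0=I$, and $Q_a=(I+S_a)/2$ for $1\le a\le m$. These are contractive projections on $\ell_r^n$. If $S_ae_i=\epsilon e_j$ with $\epsilon=\pm1$, then $(Q_ax)_i=(x_i+\epsilon x_j)/2$.

Let $D$ be the power of $2$ with $r^5\le D<2r^5$, and set
$$K=\sqrt r/2000,\qquad M=2^{2m+1},\qquad R=D^{10M}.$$
To each $1\le a\le m$ we assign the set of heights
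$$H_a=\{D^{10j}: j\in\mathbb Z,\ j\equiv2^{2a-1}\text{ or }2^{2a}\pmod M\}.$$
For $t>0$ let $d(t,H_a)=\min_{h\in H_a}\max\{t/h,h/t\}$. Heights belonging to different indices differ by a factor of at least $D^{20}$. Define
$$\Psi_0(t)=|t|^r,\qquad \Psi_a(t)=D^r\int_0^{|t|}rs^{r-1}\,d(s,H_a)^{-r/2}\,ds\quad(1\le a\le m).$$

**Lemma 3.5.** *The functions $\Psi_a$ are even and convex. For $t>0$ and $\lambda\ge1$ they satisfy*
$$\Psi_a(t)\le(Dt)^r,\qquad \lambda^{r/2}\Psi_a(t)\le\Psi_a(\lambda t)\le\lambda^{3r/2}\Psi_a(t).$$
*Moreover, for $a\ge1$,*

i) *if $d(t,H_a)\le2$, then $\Psi_a(t)\ge(Dt/2)^r$;*

ii) *if $d(t,H_a)\ge D^3$, then $\Psi_a(t)\le t^r$.*

*Proof:* We have $d(s,H_a)\ge1$, and multiplying $s$ by $\lambda$ changes $d(s,H_a)$ by a factor of at most $\lambda$. This gives the displayed inequalities and shows that the integrand is increasing. It also shows that $\Psi_a(t)$ lies between $2/3$ and $2$ times $(Dt)^rd(t,H_a)^{-r/2}$, which gives (i) and (ii). ∎

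Let $X$ be $\mathbb R^n$ with the norm whose unit ball is $\{x:\rho(x)\le1\}$, where
$$\rho(x)=\sum_{a=0}^m\sum_{i=1}^n\Psi_a\bigl((Q_ax)_i\bigr).$$
Lemma 3.5 gives
$$\|x\|_r\le\|x\|_X\le2D\|x\|_r,\qquad\text{and}\qquad \rho(x)\le2^{r/2}\ \Longrightarrow\ \|x\|_X\le2. \tag{1}$$
In particular, if $\|T\|_X\le K$, then $\|T\|_r\le2DK\le D^2-1$.

Partition $(0,\infty)$ into the $\log_2R$ classes
$$I_q=\bigcup_{j\in\mathbb Z}[2^qR^j,2^{q+1}R^j)\qquad(0\le q<\log_2R).$$
The next lemma is the reason that each index has two heights in each period.

**Lemma 3.6.** *Given $a\ge1$ and classes $I_q$, $I_{q'}$, there is $t\in(D^{-4}R^{-1},D^{-4}]$ such that*

i) *$d(ts,H_a)\le2$ for all $s\in I_{q'}$;*

ii) *$d(ts,H_b)\ge D^3$ for all $s\in I_q$ and all $1\le b\le m$ with $b\ne a$.*

*Proof:* For $\nu=2a-1$ and $\nu=2a$, choose $t_\nu$ in the given interval with $t_\nu2^{q'}\in D^{10\cdot2^\nu}R^{\mathbb Z}$. Both choices satisfy (i).

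If $t_\nu$ fails (ii), then $t_\nu2^q$ is within a factor $2D^3$ of $D^{10\cdot2^{\nu'}}R^{\mathbb Z}$ for some $\nu'\in\{1,\dots,2m\}\setminus\{2a-1,2a\}$. Suppose that both choices fail. Dividing the two relations and using $4D^6<D^{10}$, we obtain
$$2^{\nu'}-2^{\nu''}\equiv2^{2a}-2^{2a-1}\pmod M$$
for two such exponents $\nu',\nu''$. The two sides differ by less than $M$, so they are equal. This forces $\nu''=2a-1$, a contradiction. ∎

For a random vector $y$ taking finitely many values in $\mathbb R^n$, write
$$\|y\|_{L_r}=(\mathbb E\|y\|_r^r)^{1/r},\qquad \sigma(y)=\Bigl(\sum_i(\mathbb Ey_i^2)^{r/2}\Bigr)^{1/r}.$$
Absolute values, maxima and minima of vectors are taken coordinatewise in the rest of this section.

**Lemma 3.7.** *We have $\sigma(Ty)\le\|T\|_r\,\sigma(y)$. If $\|y\|_r\le B$ always, and $\bar y$ is an independent copy of $y$, then*
$$\mathbb E\bigl\|\min\{|y|,|\bar y|\}\bigr\|_r^r\le B^{r-2}\sigma(y)^2.$$

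*Proof:* Let $G$ be a centered Gaussian vector with $\mathbb EG_iG_j=\mathbb Ey_iy_j$. Then $(\mathbb E\|TG\|_r^r)^{1/r}$ is a constant multiple of $\sigma(Ty)$, with the constant independent of $T$. This proves the first claim. For the second, the left side is at most $\sum_i\mathbb Ey_i^2\,\mathbb E|\bar y_i|^{r-2}$. Now apply the inequalities of Hölder and Jensen. ∎

We come to the main result of this section.

**Lemma 3.8.** *Suppose that $\|T\|_X\le K$ and $D^{-3r^2}\le\eta\le1$. Let $y$ be a finitely valued random vector such that*
$$\|y\|_r\le1\ \text{always},\qquad\|y\|_{L_r}\le\eta,\qquad\sigma(y)\le D^{-5r^4}.$$
*Then for $1\le a\le m$,*
$$\|(TS_a-S_aT)y\|_{L_r}\le\delta\eta,\qquad\text{where }\ \delta=256(\log_2R)^2K^{3/2}/D.$$

*Proof:* Put $\delta_0=64K^{3/2}/D$. We have
$$TS_a-S_aT=2(Q_{\bar a}TQ_a-Q_aTQ_{\bar a}),$$
and both $Q_ay$ and $Q_{\bar a}y$ satisfy the hypotheses on $y$. So it suffices to prove $\|Q_aTy\|_{L_r}\le(\log_2R)^2\delta_0\eta$ when $Q_ay=0$.

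In that case $|y_i|=|y_j|$ whenever $S_ae_i=\pm e_j$. Split $y$ into $\log_2R$ pieces according to the class of $|y_i|$. Each piece lies in $\ker Q_a$ and satisfies the hypotheses. Split the image of each piece in the same way.

We are reduced to the following situation. We have $Q_ay=0$, and the nonzero $|y_i|$ lie in one class $I_q$. We put $z=Q_aTy$, and let $\hat z$ consist of those coordinates of $z$ whose moduli lie in $I_{q'}$. We must show that $\|\hat z\|_{L_r}\le\delta_0\eta$. Suppose that this is false.

Take $t$ from Lemma 3.6, and let $J=\lfloor(t\eta)^{-r}\rfloor$. Then
$$\tfrac12\le J(t\eta)^r\le1\qquad\text{and}\qquad J\le D^{4r^3}.$$
Let $y^1,\dots,y^J$ be independent copies of $y$, with corresponding $z^l$ and $\hat z^l$. Measure their overlap by
$$O_y=\sum_{l<l'}\min\{|y^l|,|y^{l'}|\},$$
and define $O_z$ similarly. We claim that with positive probability
$$t^r\sum_l\|y^l\|_r^r\le8,\qquad t^r\sum_l\|\hat z^l\|_r^r\ge\tfrac14\delta_0^r,\qquad \|O_y\|_r,\ \|O_z\|_r\le D^{-2}. \tag{2}$$

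The first inequality fails with probability at most $1/8$, by Markov's inequality. Since $\|\hat z\|_r\le D^2$, Chebyshev's inequality shows that the second fails with probability at most
$$\frac{4D^{2r}}{J\,\mathbb E\|\hat z\|_r^r}\le8(D^2t/\delta_0)^r\le8D^{-r}.$$
By Lemma 3.7, both $\mathbb E\|O_y\|_r$ and $\mathbb E\|O_z\|_r$ are at most $J^2D^2\sigma(y)^{2/r}\le D^{-3}$. So the last pair of inequalities fails with probability at most $2/D$. This proves the claim. Fix an outcome for which (2) holds.

Let $Y=t\sum_ly^l$. Define $Y^\circ_i=ty_i^l$, where $l$ is the least index that maximizes $|y_i^l|$. The same $l$ is chosen at coordinates paired by $S_a$, so $Q_aY^\circ=0$. For $b\ge1$ with $b\ne a$, convexity and part (ii) of Lemmas 3.5 and 3.6 give
$$\sum_i\Psi_b((Q_bY^\circ)_i)\le\sum_i\Psi_b(Y_i^\circ)\le\|Y^\circ\|_r^r\le8.$$
Hence $\rho(Y^\circ)\le8m$, and $\|Y^\circ\|_X\le2$ by (1). Also $|Y-Y^\circ|\le O_y$, so $\|Y\|_X\le3$ and $\|TY\|_X\le3K$.

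Now let $W=t\max_l|\hat z^l|$. Then
$$W\le t\max_l|z^l|\le|Q_aTY|+O_z.$$
We know that $\sum_i\Psi_a((Q_aTY)_i/3K)\le1$ and $\sum_i\Psi_a((O_z)_i)\le1$. By convexity, $\sum_i\Psi_a(W_i/4K)\le1$. Part (i) of Lemmas 3.5 and 3.6 applies to every nonzero coordinate of $W$, and so
$$(D/2)^r\|W\|_r^r\le\sum_i\Psi_a(W_i)\le(4K)^{3r/2}.$$
That is, $\|W\|_r\le\delta_0/4$. Therefore
$$t^r\sum_l\|\hat z^l\|_r^r\le\|W\|_r^r+\|O_z\|_r^r\le2(\delta_0/4)^r,$$
which contradicts (2). ∎

## 4. The Proof of Theorem 2.1 — Part II

In the next two propositions, $P$ is a projection on $X$ with range $E$ of dimension $k\ge1$.

We let $\alpha$ and $\beta$ range over the pairs $(a,i)$ with $0\le a\le m$ and $1\le i\le n$, and we write $\Psi_\alpha=\Psi_a$. Define
$$\iota:\ell_r^n\to\ell_r^{(m+1)n},\qquad(\iota x)_{(a,i)}=(Q_ax)_i.$$
Then $\|x\|_r\le\|\iota x\|_r\le2\|x\|_r$. Apply Theorem 3.1 with $p=r$ to $\iota E$, obtaining $w_\alpha$ and $u_\alpha$. The kernel mentioned in Section 2 is $\langle u_\alpha,u_\beta\rangle$. We measure its large entries by
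$$\kappa_\alpha=\sum_\beta w_\beta|\langle u_\alpha,u_\beta\rangle|^3\le1,\qquad\kappa=\frac1k\sum_\alpha w_\alpha\kappa_\alpha .$$

The first case is that $\kappa$ is small. Here we compare a Gaussian vector in $E$ with a bounded vector.

**Proposition 4.1.** *If $\kappa<D^{-2r^2}$, then $\|P\|_X>K$.*

*Proof:* Suppose that $\|P\|_X\le K$. Put $s_\alpha=\theta(w_\alpha/k)^{1/r}$, where $\theta>0$ is chosen so that
$$\sum_\alpha\Psi_\alpha(s_\alpha)=1.$$
Let $\gamma$ be a standard Gaussian vector in $\mathbb R^k$. Put $v_\alpha=s_\alpha u_\alpha$ and $g_\alpha=\langle u_\alpha,\gamma\rangle$. Let $y\in E$ be the Gaussian vector with $\iota y=(s_\alpha g_\alpha)_\alpha$.

We abbreviate the subscript $(0,i)$ to $i$. If $S_ae_i=\epsilon e_j$, then $v_{(a,i)}=(v_i+\epsilon v_j)/2$. Since $\sum_is_i^r\le1$, it follows that
$$\theta^r=\sum_\alpha s_\alpha^r\le m+1.$$

*The bounded vector.* Put $\varepsilon_\alpha=s_\alpha\operatorname{sign}g_\alpha$, which is an odd function of $v_\alpha$. Call a pair $\{i,j\}$ with $i\neq j$ *$a$-active* if
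$$S_ae_i=\pm e_j,\qquad 0<\max\{s_i,s_j\}\le2\min\{s_i,s_j\},\qquad d(\max\{s_i,s_j\},H_a)<D^3.$$
If $i$ lies in such a pair, then $d(s_i,H_a)<2D^3$. This determines $a$, and hence $j$. So we may define
$$\tilde y_i=\begin{cases}\varepsilon_{(a,i)}+\varepsilon_{(\bar a,i)}&\text{if $i$ lies in an $a$-active pair,}\\ \varepsilon_i&\text{if $i$ lies in no active pair.}\end{cases}$$
In both cases $|\tilde y_i|\le3s_i$.

Let $a\ge1$, $S_ae_i=\epsilon e_j$ and $s=\max\{s_i,s_j\}$. Then $|(Q_a\tilde y)_i|\le3s$. If $s>0$, there are four possibilities.

- If $j=i$, then $(Q_a\tilde y)_i$ is $\tilde y_i$ or $0$, and $|(Q_a\tilde y)_i|\le3s_{(a,i)}$.
- If $\{i,j\}$ is $a$-active, then $v_{(a,j)}=\epsilon v_{(a,i)}$ and $v_{(\bar a,j)}=-\epsilon v_{(\bar a,i)}$. Hence $(Q_a\tilde y)_i=\varepsilon_{(a,i)}$.
- If $s>2\min\{s_i,s_j\}$, then $s_{(a,i)}\ge s/4$. Hence $|(Q_a\tilde y)_i|\le12s_{(a,i)}$.
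- Otherwise $d(s,H_a)\ge D^3$. Hence $\Psi_a((Q_a\tilde y)_i/3)\le s^r\le s_i^r+s_j^r$.

Summing, we get $\rho(\tilde y/12)\le1+2m$. By (1),
$$\|\tilde y\|_X\le24\quad\text{always}. \tag{3}$$

*A functional that detects the Gaussian tail.* Let $g$ be a standard Gaussian variable, and put
$$\chi(t)=\frac{\operatorname{sign}(t)\,\mathbf 1_{\{|t|>\sqrt r\}}}{\Pr(|g|>\sqrt r)}.$$
Since $\Pr(|g|>\sqrt r)\ge e^{-r}$, we have $|\chi|\le e^r$. Also $\mathbb E|\chi(g)|=1$ and $\mathbb E\,g\chi(g)\ge\sqrt r$.

Let $b_\alpha=\Psi_\alpha(s_\alpha)/s_\alpha$, with $b_\alpha=0$ if $s_\alpha=0$. Define the random functional
$$\phi=\iota^*\bigl((b_\alpha\chi(g_\alpha))_\alpha\bigr).$$
Then $\mathbb E\langle y,\phi\rangle\ge\sqrt r$.

To estimate its norm, let $\rho(x)\le1$, and for $s_\alpha>0$ put $t=|(\iota x)_\alpha|/s_\alpha$. If $t>e^4$, then $te^r\le t^{r/2}$, so $te^r\Psi_\alpha(s_\alpha)\le\Psi_\alpha((\iota x)_\alpha)$ by Lemma 3.5. Thus, whatever the value of $t$,
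$$b_\alpha|\chi(g_\alpha)|\,|(\iota x)_\alpha|\le\Psi_\alpha((\iota x)_\alpha)+e^4\Psi_\alpha(s_\alpha)|\chi(g_\alpha)|.$$
Sum over $\alpha$, take the supremum over $x$, and then take expectations. This gives $\mathbb E\|\phi\|_{X^*}\le1+e^4<56$. With (3), we obtain $\mathbb E\langle P\tilde y,\phi\rangle\le1344K$.

Let $\mu=\sqrt{2/\pi}$ and $z=\tilde y-\mu y$. Since $Py=y$,
$$|\mathbb E\langle Pz,\phi\rangle|\ge\mu\sqrt r-1344K\ge1. \tag{4}$$

*The remainder.* Put $\zeta_\alpha=s_\alpha(\operatorname{sign}g_\alpha-\mu g_\alpha)$. Each $z_i$ is a sum of at most two distinct terms $\zeta_{(a,i)}$. The function $\operatorname{sign}t-\mu t$ has Gaussian $L_2$ norm at most $1$, and its Hermite expansion begins in degree $3$. By Mehler's formula,
$$|\mathbb E\,\zeta_\alpha\chi(g_\beta)|\le e^rs_\alpha|\langle u_\alpha,u_\beta\rangle|^3.$$
Now $b_\beta\le D^rs_\beta^{r-1}$ and $s_\beta^r\le(m+1)w_\beta/k$. Hence
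$$\|\mathbb E\,\zeta_\alpha\phi\|_{r'}\le2(eD)^rs_\alpha\bigl((m+1)\kappa_\alpha/k\bigr)^{1/r'}.$$
Since $\kappa_\alpha^{r/r'}\le\kappa_\alpha$, it follows that
$$\Bigl(\sum_i\|\mathbb E\,z_i\phi\|_{r'}^r\Bigr)^{1/r}\le4(m+1)(eD)^rk^{-1/r'}\kappa^{1/r}.$$
Lemma 3.2 gives $N(P)\le D^2k^{1/r'}$. So by Hölder's inequality
$$|\mathbb E\langle Pz,\phi\rangle|=\Bigl|\sum_i\langle Pe_i,\mathbb E\,z_i\phi\rangle\Bigr|\le4(m+1)D^2(eD)^r\kappa^{1/r}\le D^{2r}\kappa^{1/r}<1.$$
This contradicts (4). ∎

In the second case we cut the kernel at a threshold. The small entries are estimated in $\ell_2$ and the large ones in $\ell_1$.

**Proposition 4.2.** *If $\kappa\ge D^{-2r^2}$ and $D^{20r^4}\le k\le n/2$, then $\|P\|_X>K$.*

*Proof:* Suppose that $\|P\|_X\le K$. Choose a random index $\omega$ with $\Pr(\omega=\alpha)=w_\alpha/k$, and let $y\in E$ be given by
$$\iota y=(w_\beta^{1/r}\langle u_\beta,u_\omega\rangle)_\beta.$$
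Then $\|y\|_r\le\|\iota y\|_r\le1$. Also $\mathbb Ey_i^2=w_i^{2/r}/k$, so
$$\sigma(y)\le k^{1/r-1/2}\le D^{-5r^4}.$$
The numbers $w_\alpha w_\beta\langle u_\alpha,u_\beta\rangle^2/k$ sum to $1$. Jensen's inequality therefore gives $\mathbb E\|\iota y\|_r^r\ge\kappa^{r-2}$. Thus
$$\eta:=\|y\|_{L_r}\ge\kappa/2\ge D^{-3r^2}.$$
So Lemma 3.8 applies to $y$, and to its image under any signed permutation.

Let $L=\lceil4c_0^{-1}r^4\log D\rceil$. Since $D\ge r^5$,
$$L\delta\le Cr^{19/4}(\log D)^3/D\le\tfrac14.$$
Let $S$ be a product of at most $L$ of the $S_a$. By telescoping, and because $Py=y$,
$$\|S^{-1}PSy-y\|_{L_r}=\|(PS-SP)y\|_{L_r}\le L\delta\eta\le\eta/4.$$
The matrix $\Phi^L(P)$ is a convex combination of such matrices $S^{-1}PS$. Put $B=\Phi^L(P)-(k/n)I$. Since $k\le n/2$, we conclude that
$$\|By\|_{L_r}\ge(1-k/n)\eta-\eta/4\ge\eta/4. \tag{5}$$

On the other hand $\|B\|_r\le D^2$, and Lemmas 3.2 and 3.4 give
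$$N(B)\le2D^{2-4r^3}k^{1/r'}.$$
Let $\tau=D^{-7r^2}$. Write $y=y'+y''$, where $y'$ retains the coordinates $i$ with $|\langle u_i,u_\omega\rangle|>\tau$.

For the small entries,
$$\|y''\|_r^r\le\tau^{r-2}\sum_iw_i\langle u_i,u_\omega\rangle^2\le\tau^{r-2},$$
and so $\|By''\|_{L_r}\le D^2\tau^{1/2}\le\eta/16$.

For the large entries,
$$\mathbb E|y_i'|\le\frac{w_i^{1/r}}{k\tau}\sum_\alpha w_\alpha\langle u_i,u_\alpha\rangle^2=\frac{w_i^{1/r}}{k\tau}.$$
By the triangle inequality and Hölder's inequality,
$$\mathbb E\|By'\|_r\le\sum_i\mathbb E|y_i'|\,\|Be_i\|_r\le\frac{k^{1/r}}{k\tau}N(B)\le2D^{2+7r^2-4r^3}.$$
Since $\|By'\|_r\le D^2$ always, it follows that
$$\mathbb E\|By'\|_r^r\le2D^{2r+7r^2-4r^3}\le(\eta/16)^r.$$
Hence $\|By\|_{L_r}\le\eta/8$, which contradicts (5). ∎

It remains to choose $r$. We recall the statement to be proved.

**Theorem 2.1.** *Let $k\ge2$ and $n\ge 2k$. There is an $n$-dimensional normed space $X$ such that every projection $P$ on $X$ of rank and corank at least $k$ satisfies*
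$$\|P\|\ge c\,(\log k)^{1/9}.$$

*Proof:* A nonzero projection has norm at least $1$. So, by decreasing $c$, we may assume that $k$ exceeds any given absolute constant. Put $r=(\log k)^{2/9}$, and let $X$ be the space of Section 3. Since $D\le r^6$,
$$\log D^{20r^4}\le120r^4\log r\le r^{9/2}=\log k.$$

One of $P$ and $I-P$ has rank between $k$ and $n/2$. Form $\kappa$ for the range of this projection.

*Case 1:* If $\kappa<D^{-2r^2}$, then its norm exceeds $K$ by Proposition 4.1.

*Case 2:* If $\kappa\ge D^{-2r^2}$, then its norm exceeds $K$ by Proposition 4.2.

In either case $\|P\|_X\ge K-1\ge K/2=(\log k)^{1/9}/4000$. ∎
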